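\documentclass[12pt]{amsproc}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\F{\mathbb F}
\def\T{\mathbb T}
\def\cH{\mathcal H}
\def\SL{{\rm SL}}

\title{The exact spectral gap of ${\rm SL}(n,\mathbb Z)$ via induction on the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Delta$ be the unnormalized Laplace operator of $\SL(n,\Z)$ for the elementary matrices. For every $n\geq 60$ we determine the supremum of all $\varepsilon$ for which $\Delta^2-\varepsilon\Delta$ is a sum of hermitian squares. It is the least eigenvalue of an explicit tridiagonal matrix and lies between $2n-7$ and $2n-6$, whereas the best earlier lower bound was $(n-2)/2$. This also gives the exact Kazhdan constant, which is asymptotic to $\sqrt{2/n}$.

The proof is an induction on $n$, starting from a published bound for $n=5$. It needs no further machine computation.
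\end{abstract}

\maketitle

\section{Introduction}

The groups $\SL(n,\Z)$ with $n\geq3$ are among Kazhdan's original examples of groups with Property (T) \cite{kazh}. The problem of computing their Kazhdan constants goes back to a question of Serre, and explicit estimates were given in \cite{burger, shalom, kass}. Exact values are known for very few infinite groups, see the account in \cite{kk}. We refer to \cite{bhv} for background.

\vspace{0.2cm}

Let $\Gamma=\SL(n,\Z)$, let $S$ consist of the $2n(n-1)$ elementary matrices $E_{ij}^{\pm1}$, and put $\Delta:=|S|-\sum_{s\in S}s$. The {\it spectral gap} $\lambda_n$ is the largest number such that ${\rm sp}(\Delta)\subset\{0\}\cup[\lambda_n,\infty)$ in all unitary representations of $\Gamma$. By work of Ozawa \cite{oz} (see also \cite[Section 2]{kn}), the equation
\begin{equation}\label{sos}
\Delta^2-\varepsilon\Delta=\sum_i b_i^*b_i
\end{equation}
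can be solved with finitely many $b_i\in\R[\Gamma]$ if $\varepsilon<\lambda_n$, and cannot be solved if $\varepsilon>\lambda_n$. Netzer and Thom \cite{nt} solved it by semidefinite programming and obtained $\lambda_3\geq\frac16$. Their method was pushed further by Fujiwara and Kabaya \cite{fk} and by Kaluba and Nowak \cite[Table 2]{kn}, whose certificates give $\lambda_3\geq0.54$, $\lambda_4\geq1.3$ and $\lambda_5\geq2.6$. Kaluba, Kielak and Nowak \cite[Section 5.1]{kkn} then symmetrized a single certificate to get $\lambda_n\geq (n-2)/2$ for all $n\geq6$. This is the best general lower bound that we know of, and it is the one listed in \cite{kk}. In the other direction, \.Zuk showed that the Kazhdan constant $\kappa_n$ of $(\Gamma,S)$ is at most $\sqrt{2/n}$, see \cite{shalom}.

In this paper we find the optimal constant in Equation \eqref{sos} for all $n\geq60$. Let $J_n$ be the symmetric tridiagonal matrix of size $n-1$ with
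$$(J_n)_{k,k}=2k(n+1),\qquad (J_n)_{k,k+1}=-2(k+1)\sqrt{k(n-k-1)},$$
and let $\beta_n$ be its least eigenvalue. We prove that
\begin{equation}\label{exact}
\lambda_n=\beta_n\quad\text{and}\quad\kappa_n=\sqrt{\frac{\beta_n}{n(n-1)}}\qquad\text{for all } n\geq60.
\end{equation}
In this range $2n-7\leq\beta_n<2n-6$, and $\beta_n=2n-6-o(1)$ as $n\to\infty$. So the known lower bound on the gap improves by a factor of about $4$, and \.Zuk's bound is asymptotically sharp, including the constant. The gap is attained in the representation $\sigma_n$ on the functions of sum zero on $\F_2^n\setminus\{0\}$, and $\Delta$ has no eigenvalue in $(0,2n-6]$ in any other irreducible representation. On the way we show that
\begin{equation}\label{lower}
\lambda_n\geq\ell_n:=\min\left\{\tfrac14(n-1)\sqrt n,\ 2n-7\right\}\qquad\text{for all } n\geq6.
\end{equation}
This exceeds $(n-2)/2$ throughout. For instance it gives $\lambda_{20}>21$ in place of $\lambda_{20}\geq 9$.

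For the random walk operator, which governs the Product Replacement Algorithm for abelian groups \cite{lp}, the gap is thus $(1+o(1))/n$. That one small permutation representation decides the gap resembles Aldous' conjecture for symmetric groups, proved in \cite{clr}. The walk on $\F_2^n\setminus\{0\}$ itself was studied in \cite{cg}.

Our induction is modelled on the treatment of Kac's walk by Carlen, Carvalho and Loss \cite{ccl}, and averaging over smaller special linear groups is also the basis of \cite{kkn}. The use of spectral measures of unipotent subgroups comes from \cite{burger, shalom}, and the dichotomy in Lemma \ref{classify} is similar to the one in Bekka's classification of characters \cite{bekka}.

We claim no new record for $n\leq6$, where direct computations are feasible. In particular, the value of $\lambda_3$ remains open. The threshold $60$ has not been optimized.

\section{Description of the induction}

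Let $n\geq6$ and $m:=n-1$. Since $0$ is isolated in the spectrum of $\Delta$ in the full group $C^*$-algebra, $\lambda_n$ belongs to this spectrum. Evaluation at $\lambda_n$ extends to a pure state, so $\lambda_n$ is an eigenvalue of $\Delta$ in some irreducible representation. We therefore consider a nontrivial irreducible unitary representation $\pi$ on a Hilbert space $\cH$, and a unit vector $v\in\cH$ with
$$\Delta v=\lambda v.$$
We mostly omit $\pi$ from the notation. With $X_{ij}:=2-E_{ij}-E_{ij}^{-1}$ put
$$R_i:=\sum_{j\neq i}X_{ij},\qquad C_i:=\sum_{j\neq i}X_{ji},\qquad \Delta_i:=\Delta-R_i-C_i.$$
Then $\sum_iR_i=\sum_iC_i=\Delta$ and $\sum_i\Delta_i=(n-2)\Delta$. The element $\Delta_i$ is the Laplace operator of the subgroup $\Gamma_i\cong\SL(m,\Z)$ generated by the $E_{jk}$ with $j,k\neq i$. If $P_i$ is the projection onto the $\Gamma_i$-fixed vectors, then $\Delta_i\geq\lambda_{n-1}(1-P_i)$. Summing over $i$ gives
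\begin{equation}\label{step}
\lambda\geq\frac{n-w}{n-2}\,\lambda_{n-1},\qquad\text{where } w:=\sum_{i=1}^n\Vert P_iv\Vert^2.
\end{equation}
The point will be that $w\leq\frac12$ for small $\lambda$, unless $\pi\cong\sigma_n$. This forces $\lambda_n$ to grow like $n^{3/2}$ until it is stopped by $\sigma_n$.

To estimate $w$ we split $P_i$. Let $U_i\cong\Z^m$ be generated by the $E_{ij}$, and $V_i\cong\Z^m$ by the $E_{ji}$, for $j\neq i$. Both groups are normalized by $\Gamma_i$. The group $H_i:=\Gamma_iU_i$ is the stabilizer of the basis vector $e_i\in\Z^n$, and its transpose is $H_i^t=\Gamma_iV_i$. Let $A_i$ and $B_i$ be the projections onto the vectors fixed by $H_i$ and $H_i^t$, respectively. Let $A_i\vee B_i$ project onto the closed span of their ranges, and put $Q_i:=P_i-A_i\vee B_i$.

The two parts are controlled by two elementary functions of $m\geq5$ and $0<s\leq2$. Put $(c_1,c_2,c_3,c_4):=(4,24,72,192)$ and, for $k\leq4$,
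$$\xi_1:=2-s,\qquad \xi_k:=2k-s-\frac1m\left(2k(k-1)+\frac{c_{k-1}}{\xi_{k-1}}\right),\qquad\rho_k:=\frac{m\xi_k^2}{c_k}.$$
If some $\xi_k$ is not positive, we stop and set $\rho_k=\dots=\rho_4=0$ instead. With $\eta:=2-\frac{9}{2m}$ define
\begin{align*}
F(m,s)&:=1+\rho_1+\rho_1\rho_2+\rho_1\rho_2\rho_3+\rho_1\rho_2\rho_3\rho_4,\\
G(m,s)&:=\frac{1.04\,s}{\eta+m(\eta-s/2)^2/4.7}.
\end{align*}
For fixed $s$, the $\xi_k$ and $F$ are nondecreasing in $m$, while $G$ is decreasing in $m$. Also, $G$ is increasing in $s$. Lemmas \ref{generic} and \ref{special} below show that
\begin{equation}\label{west}
w\leq\frac{9}{4F(m,s)}+G(m,s)\qquad\text{if }\pi\not\cong\sigma_n\text{ and }\lambda\leq sm.
\end{equation}

We now insert numbers, assuming $\pi\not\cong\sigma_n$. Each row of the following table is computed for the smallest $n$ in its range, and the $\xi_k$ are rounded down. By monotonicity, the bound on $w$ holds in the whole range whenever $\lambda\leq sm$. Note that $s\geq\frac14\sqrt n$ in every row.
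$$\begin{array}{c|c|l|c|c|c}
n&s&\xi_1,\xi_2,\ldots&F\geq&G\leq&w\leq\\ \hline
6,7&0.67&1.33,\ 1.92&4.9&0.41&0.87\\
8&0.71&1.29,\ 2.27,\ 2.06&10&0.26&1/2\\
9,\ldots,11&0.83&1.17,\ 2.24,\ 2.33&11&0.27&1/2\\
12,\ldots,21&1.15&0.85,\ 2.05,\ 2.69,\ 2.24&12&0.30&1/2\\
22,\ldots,44&1.66&0.34,\ 1.58,\ 3.04,\ 4.07&12&0.30&1/2
\end{array}$$
For $n\geq45$ and $\lambda\leq2n-6$ we take $s=2-4/m$. Then $\xi_1=4/m$, $\xi_2=1$, $\xi_3=4-32/m$ and $\xi_4\geq5$, so that $F\geq1+\frac16(1+\rho_3+\rho_3\rho_4)$. Here $\rho_3\geq6.5$ and $\rho_4\geq5.7$, hence $F\geq8.4$. As $G\leq G(44,2)\leq0.23$, we get $w\leq\frac12$. For $n\geq60$ we even have $\rho_3\geq9.7$, $\rho_4\geq7.6$, $F\geq15$ and $G\leq G(59,2)\leq0.17$. Altogether, for $\pi\not\cong\sigma_n$,
\begin{equation}\label{half}
w\leq\tfrac12\ \text{ if } n\geq8,\ \lambda\leq\ell_n,\qquad\quad w\leq\tfrac13\ \text{ if } n\geq60,\ \lambda\leq2n-6.
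\end{equation}

Let us deduce \eqref{lower}, choosing $\pi$ and $v$ with $\lambda=\lambda_n$. By Lemma \ref{two} below we have $\sigma_n(\Delta)\geq n-1$ for $n=6,7$. From $\lambda_5\geq2.6$, the first row of the table and \eqref{step} we thus get
$$\lambda_6\geq\min\left\{3.35,\ \tfrac{5.13}{4}\cdot2.6\right\}\geq3.3,\qquad\lambda_7\geq\min\left\{4.02,\ \tfrac{6.13}{5}\cdot3.3\right\}\geq4,$$
which settles $n=6,7$. Let $n\geq8$, assume $\lambda_{n-1}\geq\ell_{n-1}$, and suppose that $\lambda_n<\ell_n$. Then $\pi\not\cong\sigma_n$ by Lemma \ref{two}, so \eqref{step} and \eqref{half} give $\lambda_n\geq\frac{n-1/2}{n-2}\ell_{n-1}$. The minimum defining $\ell_n$ equals $2n-7$ precisely for $n\geq59$. So for $n\leq59$ we obtain
$$\lambda_n\geq\tfrac14\left(n-\tfrac12\right)\sqrt{n-1}\geq\tfrac14(n-1)\sqrt n,$$
and for $n\geq60$ we obtain $\lambda_n\geq 2n-9+\frac32\cdot\frac{2n-9}{n-2}\geq2n-7$. Both contradict $\lambda_n<\ell_n$, and \eqref{lower} follows.

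Now let $n\geq60$, and suppose that $\Delta$ has an eigenvalue $\lambda\in(0,2n-6]$ in an irreducible representation $\pi\not\cong\sigma_n$. Then \eqref{lower}, \eqref{step} and \eqref{half} give the contradiction
$$\lambda\geq\frac{n-1/3}{n-2}(2n-9)=2n-9+\frac53\left(2-\frac5{n-2}\right)>2n-6.$$
By Lemma \ref{two}, the least eigenvalue of $\sigma_n(\Delta)$ is $\beta_n<2n-6$. Hence $\lambda_n=\beta_n$.

Finally, $\kappa_n$ is the infimum of $\max_{i\neq j}\Vert E_{ij}u-u\Vert$ over all unit vectors $u$ in representations without nonzero fixed vectors. From $\langle\Delta u,u\rangle=\sum_{i\neq j}\Vert E_{ij}u-u\Vert^2$ we get $n(n-1)\kappa_n^2\geq\beta_n$. For the eigenvector in Lemma \ref{two} all summands agree, so equality holds. This proves \eqref{exact}. Note that the bound on $\lambda_5$ only serves to make the threshold explicit: started from $\lambda_{49}>0$, the same induction gives \eqref{exact} for all large $n$.

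\vspace{0.2cm}

It remains to prove the lemmas. The first one deals with $\sigma_n$, which is irreducible since $\Gamma$ acts doubly transitively on $\F_2^n\setminus\{0\}$.

\begin{lemma}\label{two}
We have $\sigma_n(\Delta)\geq n-1$ for $6\leq n\leq16$, and $\sigma_n(\Delta)\geq\ell_n$ for all $n\geq6$. For $n\geq50$ the least eigenvalue of $\sigma_n(\Delta)$ is $\beta_n$, it has an eigenvector invariant under permutations of the coordinates, and $2n-7\leq\beta_n<2n-6$. Moreover, $2n-6-\beta_n\to0$.
\end{lemma}

\begin{proof}
The {\it weight} of a vector is the number of its nonzero coordinates. On $\ell^2(\F_2^n)=1\oplus1\oplus\sigma_n$ let $W$ be multiplication by the weight. Let $L$ send $\delta_x$ to the sum of all $\delta_{x'}$, where $x'$ arises from $x$ by changing one $0$ to $1$. Counting generators gives
$$\Delta=2mW-2LW-2WL^*.$$
By the representation theory of $\mathfrak{sl}_2$, the space is an orthogonal sum of subspaces with orthonormal bases $f_j,\ldots,f_{n-j}$, where $Wf_k=kf_k$ and $Lf_k=\sqrt{(k+1-j)(n-k-j)}f_{k+1}$. On such a subspace $\Delta$ is tridiagonal, with entries $2km$ and $-2k\sqrt{(k+1-j)(n-k-j)}$.

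The value $j=0$ occurs once, for the permutation invariant functions. After removing $f_0$, the matrix is $D^tD$, where $D$ is the $m\times n$ matrix with nonzero entries $D_{k,k}=\sqrt{2k(n-k)}$ and $D_{k,k+1}=-\sqrt{2k(k+1)}$. As $D$ has rank $m$, the nonzero eigenvalues are the eigenvalues of $DD^t=J_n$. Let $J_n'$ be the matrix for $j=1$. For $j>1$ the range of indices and the absolute values of the off-diagonal entries are smaller than for $j=1$. Replacing a vector by its entrywise absolute value, we see that the least eigenvalue is then at least that of $J_n'$. So it suffices to study $J_n$ and $J_n'$.

Let $y_0=0$ and $y_1,\ldots,y_m>0$. We bound the off-diagonal terms of the quadratic forms of $\frac12J_n$ and $\frac12J_n'$ by $2|a x_kx_{k+1}|\leq a^2x_k^2/y_k+y_kx_{k+1}^2$. This shows that $J_n\geq2n+2-2t$ if
\begin{equation}\label{testa}
y_{k-1}+\frac{k(k+1)^2(m-k)}{y_k}\leq(k-1)(m+2)+t\qquad(1\leq k\leq m),
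\end{equation}
and that $J_n'\geq2n-2-2t$ if
\begin{equation}\label{testb}
y_{k-1}+\frac{k^3(m-k)}{y_k}\leq(k-1)m+t\qquad(1\leq k\leq m).
\end{equation}

Let $n\leq16$. For $y_k=(k+1)(k+2)$, the left side of \eqref{testa} is $\frac23(m-1)$ if $k=1$, and $(k-1)(m+2)+\frac{2(m+2)}{k+2}$ otherwise. So $t=\frac m2+2$ is admissible. For $y_k=k(k+1)$, the left side of \eqref{testb} is $(k-1)m+\frac{m-k}{k+1}$, so $t=\frac m2$ is admissible. Thus $\sigma_n(\Delta)\geq n-1\geq\ell_n$.

For larger $n$ we list the first few $y_k$, and continue with $y_k=z_k:=k(k+1)^2/(k-1)$ in \eqref{testa} and with $y_k=z_k':=k^3/(k-1)$ in \eqref{testb}.
$$\begin{array}{c|c|c|l}
&m&t&y_1,y_2,\ldots\\ \hline
\eqref{testa}&16,\ldots,48&8&(m-1)/2,\ 24,\ 32,\ 40,\ 50,\ 62\\
\eqref{testb}&16,\ldots,48&6&m/6,\ 12\\
\eqref{testa}&\geq49&4.5&8(m-1)/9,\ m+18,\ 56,\ 45,\ 49,\ 61,\\
&&&75.5,\ 93,\ 112.7,\ 134.6,\ 158.5\\
\eqref{testb}&\geq49&2&m/2,\ 16,\ 15,\ 22
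\end{array}$$
For $k$ beyond the list, the conditions read $y_{k-1}\leq(k-1)(k+2)+t$ and $y_{k-1}\leq k(k-1)+t$, respectively. They hold when $y_{k-1}$ is the last listed value, and afterwards because
$$z_{k-1}=(k-1)(k+2)+4+\tfrac4{k-2},\qquad z'_{k-1}=k(k-1)+1+\tfrac1{k-2}.$$
For $k=1$ the conditions are clear, and for $k=2$ in the third case the condition amounts to $(m-39)^2+m/2\geq0$. All remaining conditions are affine in $m$. In the first two cases they hold at $m=16$ and $m=48$. In the last two cases they hold at $m=49$, and the slope of the left side does not exceed that of the right side.

Hence $\sigma_n(\Delta)\geq2n-14$ for $17\leq n\leq49$. This is at least the convex function $\frac14(n-1)\sqrt n$, as one sees at the two endpoints. For $n\geq50$ we have obtained $J_n\geq2n-7$ and $J_n'\geq2n-6$. The upper left $3\times3$ minor of $\frac12J_n-(n-3)$ equals $16(23-m)<0$, so $\beta_n<2n-6$. Thus $\beta_n$ is the least eigenvalue of $\sigma_n(\Delta)$.

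For the limit let $t=4+2\delta$ with $\delta>0$, and fix $K\geq3$ with $4/(K-1)\leq\delta$. Take $y_1=4m/t$, $y_2=9t/\delta$, $y_k=z_k+\delta$ for $3\leq k\leq K$, and $y_k=z_k$ for $k>K$. Then \eqref{testa} holds for $k\leq2$ and $k>K$. For $3\leq k\leq K$ the left side has strictly smaller slope, so it holds once $m$ is large. Then $\beta_n\geq2n-6-4\delta$.
\end{proof}

Next we need some facts on the torus $\T^m=(\R/2\pi\Z)^m$. Its points of exact order $q$ form one $\SL(m,\Z)$-orbit $O_q$, and for $m\geq5$
\begin{equation}\label{count}
|O_q|=q^m\prod_{p\mid q}(1-p^{-m})\geq\frac{q^m}{\zeta(5)}\geq\frac{q^m}{1.04}.
\end{equation}
The first assertion of the following lemma is well known, compare \cite{burger, bekka}.

\begin{lemma}\label{torus}
Let $m\geq5$ and let $\mu$ be a finite positive $\SL(m,\Z)$-invariant measure on $\T^m$. Then $\mu$ is a sum of multiples of Haar measure and of the uniform measures on the sets $O_q$. Put $R(\theta):=\sum_j(2-2\cos\theta_j)$ and $h:=2m-\frac92$. If $\mu(\{0\})=0$, then for all $t\in\R$
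$$\int\frac{(t-R)^2}{R}\,d\mu\leq K_t\cdot\mu(\T^m),\qquad K_t:=1.04\left(\frac{(t-h)^2}{h}+4.7\right).$$
\end{lemma}

\begin{proof}
Assign to $\theta$ the subspace of $\mathbb Q^m$ spanned by all $k\in\Z^m$ with $k\cdot\theta=0$. A proper nonzero subspace has an infinite orbit, so its preimage is a null set. After removing the torsion points we may thus assume that $k\cdot\theta\neq0$ almost everywhere, for each $k\neq0$. By invariance $\hat\mu(k)=\hat\mu(d,dl,0,\ldots,0)$ for all $l\in\Z$, where $d=\gcd(k)$. Averaging over $l$ gives $\hat\mu(k)=0$, which proves the first assertion.

Fix $q\geq2$ and put $\delta:=\pi/q$. The following sums run over all $\theta$ with $q\theta=0$. Let $f(\theta):=1/R(\theta)$ for $\theta\neq0$, and $f(0):=0$. Fix $j$, and let $\theta'$ arise from $\theta$ by adding $2\delta$ to $\theta_j$. Summation by parts gives
\begin{equation}\label{parts}
\sum_\theta f(\theta)\cos\theta_j=\sum_\theta\frac{\sin(\theta_j+\delta)}{2\sin\delta}\left(f(\theta)-f(\theta')\right).
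\end{equation}
Put $a:=|1-e^{i\theta_j}|$ and $a':=|1-e^{i\theta_j'}|$. We claim that each term on the right is at most $\frac98\left(a^2f(\theta)^2+a'^2f(\theta')^2\right)$. If $\theta=0$ or $\theta'=0$, the term is negative. Otherwise write $R=R(\theta)$ and $R'=R(\theta')$. Since $R'-R=4\sin(\theta_j+\delta)\sin\delta$, the term equals
$$\frac{2\sin^2(\theta_j+\delta)}{RR'}\leq\frac{(a+a')^2}{2RR'}.$$
If $aa'\neq0$, then $a,a'\geq2\sin\delta\geq|a-a'|$. Hence $\frac12\leq a/a'\leq2$ and $(a+a')^2\leq\frac92aa'$, and the claim follows from the inequality of arithmetic and geometric means. If $a=0$, then $R\geq4\sin^2\delta=a'^2$, so $R'\leq2R$ and the term is at most $a'^2/R'^2$. The case $a'=0$ is symmetric.

Summing \eqref{parts} over $j$ now yields $m\sum f-\frac12(q^m-1)\leq\frac94\sum f$, that is, $\sum f\leq(q^m-1)/h$. With $\sum R=2mq^m$ we get
$$\sum_{\theta\neq0}\frac{(t-R)^2}{R}\leq(q^m-1)\left(\frac{t^2}h-2t\right)+2mq^m\leq q^m\left(\frac{(t-h)^2}h+\frac92\right)+h.$$
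Since $h\leq0.2\cdot2^m$ and the summands are nonnegative, \eqref{count} gives the estimate for the uniform measure on $O_q$. For Haar measure let $q\to\infty$ and apply Fatou's lemma.
\end{proof}

\begin{lemma}\label{generic}
If $\lambda\leq sm$ with $s\leq2$, then $\sum_i\Vert Q_iv\Vert^2\leq G(m,s)$.
\end{lemma}

\begin{proof}
Put $u_i:=Q_iv$ and $\omega:=\sum_i\Vert u_i\Vert^2$. As $u_i$ is $\Gamma_i$-fixed, its spectral measure for $U_i\cong\Z^m$ is $\SL(m,\Z)$-invariant. The projection of $u_i$ onto the $U_i$-fixed vectors is $H_i$-fixed, hence orthogonal to $u_i$, hence zero. So the measure has no atom at $0$. The operator $R_i$ corresponds to the function $R$. By Lemma \ref{torus}, the vector $y_i:=(t-R_i)R_i^{-1/2}u_i$ is therefore defined, and $\Vert y_i\Vert^2\leq K_t\Vert u_i\Vert^2$. Since $\sum_i\Vert R_i^{1/2}v\Vert^2=\lambda$, we obtain
$$\Big|\sum_i\langle(t-R_i)u_i,v\rangle\Big|=\Big|\sum_i\langle y_i,R_i^{1/2}v\rangle\Big|\leq\sqrt{K_t\omega\lambda}.$$
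The same holds for $C_i$, using $V_i$. On the other hand $(R_i+C_i)u_i=\Delta u_i$ and $\langle\Delta u_i,v\rangle=\lambda\Vert u_i\Vert^2$. Adding the two estimates gives $(2t-\lambda)\omega\leq2\sqrt{K_t\omega\lambda}$. We have $d:=h-\lambda/2>0$, and the choice $t=h+4.7h/d$ leads to
$$\omega\leq\frac{\lambda K_t}{(t-\lambda/2)^2}=\frac{1.04\,\lambda}{h+d^2/4.7}=G(m,\lambda/m)\leq G(m,s).\qedhere$$
\end{proof}

In order to treat $A_i$ and $B_i$, we identify the representations in which they can be nonzero.

\begin{lemma}\label{classify}
An irreducible unitary representation of $\Gamma$ with a nonzero $H_1$-fixed vector embeds into $\ell^2((\Z/q)^n)$ for some $q\geq1$, or into $\ell^2(\Z^n\setminus\{0\})$.
\end{lemma}

\begin{proof}
Let $\Gamma(q)$ be the kernel of reduction modulo $q$. If it fixes a nonzero vector, then it acts trivially, by irreducibility. The image of $H_1$ in $\SL(n,\Z/q)$ is the full stabilizer of $e_1$, so Frobenius reciprocity gives the first alternative. Assume from now on that no $\Gamma(q)$ fixes a nonzero vector.

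Let $u$ be an $H_1$-fixed unit vector. For a primitive vector $x=ge_1\in\Z^n$ put $u_x:=gu$. The involution ${\rm diag}(-1,-1,1,\ldots,1)$ normalizes $H_1$, so we can choose $u$ with $u_{-x}=\pm u_x$ for a fixed sign.

We first show that the spectral measure of $u$ for $V_1$ is Haar measure. By Lemma \ref{torus} it is enough to show, for each $q\geq1$, that the projection $z$ of $u$ onto the vectors fixed by all $E_{j1}^q$ vanishes. Suppose $z\neq0$. The vector $z$ is $\Gamma_1$-fixed, so the function $x\mapsto\langle u_x,z\rangle$ is invariant under $\Gamma_1$ and $E_{31}^q$. Let $g\in\Gamma(qN)$ for some $N\geq1$. Using $\Gamma_1$, then $E_{31}^q$, then $\Gamma_1$ again, we can move $ge_1$ successively to
$$(a,c,0,\ldots,0),\qquad(a,c,qa,0,\ldots,0),\qquad(a,q,0,\ldots,0).$$
Here $a\equiv1$ modulo $qN$, $q\mid c$ and $\gcd(a,c)=1$, so that $\gcd(c,qa)=q$. The last vector is $E_{12}^kx_0$, where $x_0=(1,q,0,\ldots,0)$ and $k=(a-1)/q\in N\Z$. Therefore
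$$\langle gu,z\rangle=\langle E_{12}^ku_{x_0},z\rangle=\int e^{ik\theta_2}\,d\nu(\theta_2,\ldots,\theta_n),$$
where $\nu$ is the complex spectral measure of the pair $u_{x_0},z$ for $U_1$. Taking $g=1$ shows that $\nu$ has total mass $\Vert z\Vert^2$.

Since $E_{1j}$ fixes $x_0$ for $j\geq3$, the measure $\nu$ is concentrated on the circle $\theta_3=\dots=\theta_n=0$. It is absolutely continuous with respect to the spectral measure of $z$, which is $\SL(m,\Z)$-invariant. By Lemma \ref{torus}, $\nu$ is thus concentrated on torsion points. Choose $N$ such that the points whose order does not divide $N$ have $|\nu|$-measure at most $\frac14\Vert z\Vert^2$. Then ${\rm Re}\langle gu,z\rangle\geq\frac12\Vert z\Vert^2$ for all $g\in\Gamma(qN)$. So the shortest vector in the closed convex hull of $\Gamma(qN)u$ is nonzero. It is fixed by $\Gamma(qN)$, a contradiction.

We conclude that $u_{e_1+ke_2}\perp u_{e_1}$ for $k\neq0$. Hence $u_{x+ky}\perp u_x$ whenever $k\neq0$ and $x,y$ are part of a basis of $\Z^n$. Now let $x\neq\pm e_1$ be primitive. Its $\Gamma_1$-orbit contains the vectors $x^{(k)}=(a,c,kc,0,\ldots,0)$ for all $k\in\Z$, where $c\geq1$ and $\gcd(a,c)=1$. As $x^{(k)},e_3$ are part of a basis, the $u_{x^{(k)}}$ are orthonormal. They all have the same inner product with $u$ as $u_x$ has, so $u_x\perp u$ by Bessel's inequality. Consequently $u_x\perp u_{x'}$ unless $x'=\pm x$, and $u_x\mapsto(\delta_x\pm\delta_{-x})/\sqrt2$ extends to the desired embedding.
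\end{proof}

\begin{lemma}\label{special}
If $\pi\not\cong\sigma_n$ and $\lambda\leq sm$ with $s\leq2$, then
$$\sum_i\Vert(A_i\vee B_i)v\Vert^2\leq\frac{9}{4F(m,s)}.$$
\end{lemma}

\begin{proof}
We will show that
\begin{equation}\label{goal}
\Vert A_iB_i\Vert\leq0.07\qquad\text{and}\qquad\sum_i\Vert A_iv\Vert^2\leq\frac{1.04}{F(m,s)}.
\end{equation}
This suffices. Indeed, the automorphism $g\mapsto(g^t)^{-1}$ fixes $\Delta$ and exchanges $H_i$ and $H_i^t$. It preserves the class of $\sigma_n$, as the Fourier transform on $\F_2^n$ shows. So the second estimate holds for $B_i$ as well. The first one gives $\Vert a+b\Vert^2\geq0.93(\Vert a\Vert^2+\Vert b\Vert^2)$ for $a\in A_i\cH$ and $b\in B_i\cH$, and hence $A_i\vee B_i\leq(A_i+B_i)/0.93$. Finally, $2.08/0.93<\frac94$.

The groups $H_i$ are conjugate, so we may assume $A_1\neq0$. By Lemma \ref{classify}, either $\cH\subset\ell^2(\Z^n\setminus\{0\})$, or $\cH\subset\ell^2((\Z/q)^n)$ with $q$ minimal. In the second case $q\geq3$, since $\pi$ is neither trivial nor $\sigma_n$. For a proper divisor $d$ of $q$, the functions supported on the $d$-torsion form a copy of $\ell^2((\Z/d)^n)$, and so do the functions factoring through $(\Z/d)^n$. By minimality and irreducibility, $\cH$ is orthogonal to both. Thus all $f\in\cH$ are supported on vectors of order $q$, and are orthogonal to the span $\mathcal O$ of the characters of order less than $q$.

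Write $f^{(i)}$ for the restriction of $f\in\cH$ to the $i$-th coordinate axis. We claim that
\begin{equation}\label{axis}
\Vert A_if\Vert^2\leq1.04\,\Vert f^{(i)}\Vert^2.
\end{equation}
Let $i=1$, say. In $\Z^n\setminus\{0\}$ the only finite $H_1$-orbits are the points of the axis, and all $H_1^t$-orbits are infinite. So in that case $A_1f=f^{(1)}$ and $B_1=0$.

In $(\Z/q)^n$, the $H_1$-orbit of $(a,y)$, with $y\in(\Z/q)^m$ of order $q/d$, consists of all $(a',y')$ with $a'\equiv a$ modulo $d$ and $y'$ of order $q/d$. By M\"obius inversion, its indicator function is a linear combination of those of the sets
$$\{(a',y')\mid a'\equiv a \bmod d,\ y'\equiv0\bmod d'\},\qquad d\mid d'\mid q.$$
These functions lie in $\mathcal O$ if $d'<q$, and are supported on the axis if $d'=q$. Hence $A_1f$ is the projection onto $\mathcal O^\perp$ of a function $\varphi$ supported on the axis. The Fourier coefficient $\hat\varphi(p)$ depends only on $p_1$, and the character $p$ lies in $\mathcal O^\perp$ whenever $(p_2,\ldots,p_n)$ has order $q$. So $\Vert\varphi\Vert^2\leq1.04\Vert A_1f\Vert^2$ by \eqref{count}. Together with $\Vert A_1f\Vert^2=\langle f,\varphi\rangle\leq\Vert f^{(1)}\Vert\Vert\varphi\Vert$ this proves \eqref{axis}.

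If $f\in\cH$ is $H_1^t$-fixed and $f(ae_1)\neq0$, then $a$ is a unit, and $f$ is constant on the $q^m$ points $(a,y)$. Thus $\Vert f^{(1)}\Vert^2\leq3^{-5}\Vert f\Vert^2$. Now \eqref{axis} gives $\Vert A_1B_1\Vert^2\leq1.04/243<0.07^2$, the first part of \eqref{goal}.

For the second part, let $v_k$ be the restriction of $v$ to the vectors of weight $k$, and put $N_k:=\Vert v_k\Vert$. Then $N_0=0$ and $N_1^2=\sum_i\Vert v^{(i)}\Vert^2$. By \eqref{axis} it remains to show that $F(m,s)N_1^2\leq1$.

A generator changes the weight by at most one. Consider a vector $x$ of weight $k$, and of order $q$ in the finite case. Exactly $\alpha_k:=2k(n-k)$ generators raise its weight. A generator $E_{ij}^{\pm1}$ lowers it if and only if $x_i\neq0$ and $x_i\pm x_j=0$. If $l$ coordinates of $x$ have order two, there are thus at most $2l(l-1)+(k-l)(k-l-1)$ such generators. Since $q\neq2$ we have $l\leq k-1$. For $k=2,3,4,5$ the number is therefore at most $d_k=2,6,12,24$, respectively. For $1\leq k\leq4$ we have $\alpha_kd_{k+1}\leq c_km$, so the Cauchy--Schwarz inequality gives
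$$|\langle\Delta v_{k+1},v_k\rangle|\leq\sqrt{c_km}\,N_kN_{k+1}.$$
Also $\langle\Delta v_k,v_k\rangle=\frac12\sum_{g\in S}\Vert gv_k-v_k\Vert^2\geq\alpha_kN_k^2$. Pairing $\Delta v=\lambda v$ with $v_k$, and setting $c_0:=0$, we find
$$(\alpha_k-sm)N_k\leq\sqrt{c_{k-1}m}\,N_{k-1}+\sqrt{c_km}\,N_{k+1}\qquad(1\leq k\leq4).$$
Since $\alpha_k=2km-2k(k-1)$, induction on $k$ shows that $\sqrt{c_km}\,N_{k+1}\geq m\xi_kN_k$, as long as $\xi_1,\ldots,\xi_{k-1}$ are positive. Hence $N_{k+1}^2\geq\rho_kN_k^2$ for $1\leq k\leq4$, and $1\geq N_1^2+\dots+N_5^2\geq F(m,s)N_1^2$.
\end{proof}

\end{document}
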